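\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
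\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Db}{\mathfrak{Db}}
\newcommand{\Bcc}{\mathcal{B}_{\operatorname{cc}}}
\newcommand{\oBcc}{\overline{\mathcal{B}}_{\operatorname{cc}}}

\begin{document}

\title[Brane Quantization and Analytic Langlands]{Brane Quantization of Hitchin Moduli Spaces and the Analytic Langlands Correspondence for All Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the hyperK\"ahler moduli space of $G$-Higgs bundles over a curve of genus at least two, Gaiotto-Witten identify the morphism space $\Hom(\oBcc,\Bcc)$ with the Hilbert space of half-densities on $\Bun_G$. For every simple complex group $G$, we show that this space has an orthogonal basis of Hecke eigenvectors indexed by the intersection of the two dual branes of opers. In particular, the spectrum of the quantum Hitchin system on each component of $\Bun_G$ is simple and consists of all opers with real monodromy. This proves the unramified analytic Langlands correspondence over $\C$ conjectured by Etingof-Frenkel-Kazhdan.
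\end{abstract}

\maketitle

\section{Introduction}
A prequantized hyperK\"ahler manifold $X$ carries a canonical coisotropic A-brane $\Bcc$ and its conjugate $\oBcc$, and brane quantization \cite{GukWit} assigns to it the Hilbert space $\Hom(\oBcc,\Bcc)$. For compact $X$, Leung-Yau \cite{LY} define this space by a Dirac operator and use an $\operatorname{Sp}(1)$-symmetry to compute it as a morphism space between B-branes. One of their motivations is the case of a Hitchin moduli space, where Gaiotto-Witten \cite{GaiWit} predict a B-model description through S-duality. In the present paper we establish that description.

Let $C$ be a compact Riemann surface of genus $g\geq2$, $G$ a connected simple complex group and $\check G$ its Langlands dual. Write $\Bun$ for the stack of $G$-bundles on $C$, $d$ for its dimension and $\Bun^\circ$ for its regularly stable locus. The Hitchin moduli space is birational to $T^*\Bun^\circ$, and following \cite{GaiWit} we take $\Hom(\oBcc,\Bcc)$ to be the space $\cH$ of square integrable half-densities on $\Bun^\circ$.

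Two families of operators are attached to $\cH$. The first consists of the Hecke operators $H_\lambda(x)$ of \cite{BK,EFK2}, for $x\in C$ and dominant coweights $\lambda$. The second is $\cA=\cD\otimes\overline{\cD}$, where $\cD$ is the algebra of quantum Hitchin Hamiltonians. By \cite{BD}, $\cD=\C[\Op]$, where $\Op\cong\C^d$ is the component of the space of $\check G$-opers selected by a fixed theta characteristic.

Denote by $\rho_\chi$ the local system of $\chi\in\Op$. The oper $\chi$ is \emph{real} if $\rho_\chi$ is isomorphic to its complex conjugate with respect to the split form of $\check G$. Fix a pinning of $\check G$. Let $\vartheta$ be the conjugation with respect to the compact form, and $*$ the pinned automorphism inducing $\lambda\mapsto\lambda^*=-w_0\lambda$. Then $\chi$ is real if and only if $\rho_\chi\cong\vartheta\rho_{\chi^*}$. The intersection of the two dual branes is the set
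\[
\cZ=\{(\chi,\chi',h):\ \chi,\chi'\in\Op,\quad h:\rho_\chi\xrightarrow{\ \sim\ }\vartheta\rho_{\chi'}\}.
\]
Let $V_\lambda$ be the irreducible representation of $\check G$ of highest weight $\lambda$, with a Hermitian product $\langle\ ,\ \rangle$ invariant under the compact form and a unit highest weight vector $v_\lambda$. A point of $\cZ$ gives a flat sesquilinear pairing $h_\lambda$ between the two associated bundles with fibre $V_\lambda$. Given a local coordinate, an oper structure provides such a bundle with a highest weight section $s_\lambda$. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be any connected simple complex group and $g\geq2$.
\begin{enumerate}
\item The operators $H_\lambda(x)$, $\lambda\neq0$, are commuting compact operators on $\cH$ with $H_\lambda(x)^*=H_{\lambda^*}(x)$. For each $\lambda$, we have $\bigcap_x\ker H_\lambda(x)=0$.
\item $\cH$ has an orthogonal basis indexed by $\cZ$. The vector $\psi$ indexed by $(\chi,\chi',h)$ satisfies
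\[
T\psi=\chi(T)\psi,\qquad \overline T\psi=\overline{\chi'(T)}\psi,\qquad H_\lambda(x)\psi=c_\lambda\, h_\lambda(s_\lambda(x),s_\lambda(x))\,\psi,
\]
where $T\in\cD$ acts in the sense of distributions and $c_\lambda\neq0$ is a normalizing constant independent of $\psi$ and $x$.
\item Every point of $\cZ$ has $\chi'=\chi^*$, and the real opers form a closed discrete subset of $\Op$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
On each connected component of $\Bun$, the joint spectrum of the quantum Hitchin Hamiltonians, defined on the span of the Hecke eigenvectors, is simple and is the set of all real opers.
\end{corollary}

These are the Compactness Conjecture and the conjectures on the spectrum in \cite[Sections 1.2, 1.3]{EFK2}, for the field $\C$ and without parabolic points. We do not treat ramification or other local fields.

\subsection{Earlier work on the analytic Langlands correspondence}
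The spectral problem was posed by Teschner \cite{Tes} in rank one and by Etingof-Frenkel-Kazhdan \cite{EFK1,EFK2} in general; see also \cite{BK2}. Compactness and the relation with real opers are known for $\operatorname{PGL}_2$ with parabolic points in genus zero \cite{EFK3}, and Klyuev \cite{Kly} treats genus one. For $\operatorname{PGL}_n$, the eigenvalue formula is derived in \cite{EFK2} from the assumed Compactness Conjecture. Ambrosino-Teschner \cite{AT} produce Hecke eigenfunctions in rank one by separation of variables, and Kazhdan-Polishchuk \cite{KP} study square integrability over non-archimedean fields. For the discreteness of real opers, see Faltings \cite{Fal} in rank one and Dimakis-Wentworth \cite{DW} for $\operatorname{SL}_n$.

\subsection{Studying the quantum Hilbert space on the whole stack}
The argument of \cite{EFK2} for $\operatorname{PGL}_n$ rests on writing an oper as a scalar differential equation. For general $G$, we embed $\cH$ into the distributions on the whole stack $\Bun$, unstable bundles included, and show that the algebra $\C[\Op\times\overline{\Op}\times\check G]$ acts there. This builds on the use of Hecke eigensheaves in \cite{EFK1,EFK2} and is a mathematical form of the Wilson operators of \cite{GaiWit}. It shows that the eigenvectors are complete and are labelled by points of $\cZ$.

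To see that every point of $\cZ$ occurs, we attach to it an obstruction to solving $\sum_i(T_i-\chi(T_i))u_i=u$ on the stack. The obstruction is non-zero for a derivative of a delta function, by the geometric Langlands equivalence \cite{GLC} and Gaitsgory's work on miraculous duality \cite{Gai}. It would vanish if $\chi$ were not in the spectrum.

Both steps need the compactness of Hecke operators, which we prove by a trace computation. Kontsevich expected a Hilbert-Schmidt property for averaged Hecke operators (see \cite[Section 1.2]{EFK2}), traces in genus zero are computed in \cite{EFK3}, and the relation between traces and group-valued Higgs fields goes back to Frenkel-Ng\^o \cite{FN}.

Section \ref{S2} proves compactness. Section \ref{S3} constructs the action of functions on $\check G$. Section \ref{S4} proves Theorem \ref{main}, and Section \ref{S5} returns to branes. The results that we quote about $D$-modules are stated in Appendix \ref{App} as (A1)--(A6).

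\section{Hecke Operators on the Quantum Hilbert Space}\label{S2}
In Subsection \ref{S21} we reduce compactness to a Hilbert-Schmidt estimate. In Subsection \ref{S22} we express the Hilbert-Schmidt norm as a volume, and in Subsection \ref{S23} we show that this volume is finite. Let $T\subset G$ be a maximal torus, $r$ its dimension and $W$ the Weyl group. The finite centre of $G$ acts trivially on all our objects and only contributes constant factors to integrals, so we suppress it.

\subsection{Hecke correspondences}\label{S21}
Fix $x\in C$ with a local coordinate $z$, and put $O=\C[[z]]$. Let $Z_\lambda$ be the stack of triples $(E,E',\varphi)$, where $\varphi:E\to E'$ is an isomorphism over $C\setminus x$ lying in $G(O)z^\lambda G(O)$ in trivializations at $x$. The projections $p,q:Z_\lambda\to\Bun$ are smooth, and their fibres are $G(O)$-orbits in the affine Grassmannian $\Gr$. The sheaf $\fa=\ad E\cap\ad E'$ is a maximal isotropic subbundle of $\fe=\ad E\oplus\ad E'$ for the difference of the Killing forms, so $\fe/\fa=\fa^\vee$. The tangent complex of $Z_\lambda$ is $R\Gamma(\fa)[1]$.

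For a vector bundle $\cF$ on $C$, put
\[
\varepsilon(\cF)=\det R\Gamma(\cF)\otimes\det R\Gamma(\cF^\vee)^{-1}.
\]
If $K$ is the canonical bundle of $\Bun$, then $K_{Z_\lambda}^2=p^*K\otimes q^*K\otimes\varepsilon(\fa)$. The line bundle $\varepsilon(\fa)$ has a canonical trivialization \cite[Theorem 1.1]{EFK2}. Hence $p^*\psi_1\,q^*\psi_2$ is a density for any half-densities $\psi_1,\psi_2$, and $H_\lambda=H_\lambda(x)$ is defined by
\begin{equation}\label{hecke}
\int\psi_1\,H_\lambda\psi_2=\int_{Z_\lambda}p^*\psi_1\,q^*\psi_2 .
\end{equation}
The transpose of $H_\lambda$ is $H_{\lambda^*}$, operators at distinct points commute, and $H_\lambda H_\mu=H_{\lambda+\mu}$; see \cite{BK} and \cite[Section 1.2]{EFK2}. These are identities between dense open parts of correspondences. By Tonelli's theorem they hold on measurable half-densities with values in $[0,\infty]$.

\begin{proposition}\label{HS}
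For $\lambda\neq0$ and $N\gg0$, the operator $H_{N\lambda}$ is Hilbert-Schmidt.
\end{proposition}

Let $\cH^{-\infty}$ be the space of generalized half-densities on the stack $\Bun$, that is, of compatible systems of distributional sections of $|K|$ on its smooth charts.

\begin{corollary}\label{compact}
The operators $H_\lambda(x)$, $\lambda\neq0$, are compact, commute, and satisfy $H_\lambda^*=H_{\lambda^*}$. Every element of $\cH$ is locally integrable on $\Bun$, and the inclusion $\cH\subset\cH^{-\infty}$ is continuous.
\end{corollary}
\begin{proof}
Restricting the integral (\ref{hecke}) to a compact subset lying over $\Bun^\circ\times\Bun^\circ$ gives a bounded operator $H'$. By positivity of the kernels,
\[
\|H'\|^{2N}=\|(H'^*H')^N\|\leq\|H_{N\lambda^*}H_{N\lambda}\|.
\]
By monotone convergence $H_\lambda$ is bounded. It is normal and has a compact power, so it is compact.

For $\psi\in\cH$ we now have $\int p^*\psi_1\,q^*|\psi|\leq\|H_\lambda\|\,\|\psi_1\|\,\|\psi\|$ for all $\psi_1\geq0$. Thus $q^*\psi$ is locally integrable on $p^{-1}(\Bun^\circ)$, continuously in $\psi$. Any two $G$-bundles are isomorphic over $C\setminus x$, so the smooth maps $q:p^{-1}(\Bun^\circ)\to\Bun$ cover $\Bun$ as $\lambda$ varies.
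\end{proof}

\subsection{The Hilbert-Schmidt norm as a volume}\label{S22}
Put $\mu=N\lambda$ and $\nu=\mu+\mu^*$.

\begin{lemma}\label{generation}
For $N\gg0$, a general point of $Z_\mu$ satisfies $H^1(\fa^\vee(-y))=0$ for all $y\in C$.
\end{lemma}
\begin{proof}
The condition is open, so one example over each component of $\Bun$ suffices. Take a stable $E$ and trivialize it on a Zariski neighbourhood of $x$. Since $\C((z))$ has infinite transcendence degree over $\C(C)$, there is $k\in G(O)$ which is a generic point of $G$ over $\C(C)$. Let $\fa_N$ correspond to the modification $\varphi=z^{N\lambda}k^{-1}$. These subsheaves of $\ad E$ decrease with $N$. Their sections lie in $\Ad_k\mathfrak p$ modulo $z^N$, where $\mathfrak p$ is a proper parabolic subalgebra determined by $\lambda$.

The pairs $(y,[s])$ with $0\neq s\in H^0(\fa_N\otimes K_C(y))$ form a decreasing sequence of closed subsets of a projective bundle over $C$. A point of their intersection gives a non-zero rational section lying in $\Ad_k\mathfrak p$. By genericity it lies in every conjugate of $\mathfrak p$, which is impossible as $\mathfrak g$ is simple. So these subsets are eventually empty, and Serre duality gives the claim.
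\end{proof}

Let $Z^\circ\subset Z_\mu$ be the dense open part where Lemma \ref{generation} holds and $E,E'\in\Bun^\circ$. It is smooth over $\Bun\times\Bun$, so $H_\mu$ has a kernel given by integration along the fibres. Therefore
\[
\|H_\mu\|_{\rm HS}^2=\operatorname{vol}(\cW),\qquad \cW=Z^\circ\times_{\Bun\times\Bun}Z^\circ=\{(E,E',\varphi_1,\varphi_2)\},
\]
where the density on $\cW$ comes from the trivialization of $K_\cW^2=\varepsilon(\fa_1)\otimes\varepsilon(\fa_2)$. We may discard nowhere dense subvarieties of $\cW$. Put $\gamma=\varphi_2^{-1}\varphi_1$, and fix $\alpha\in H^0(K_C)$ with simple zeros, none of them at $x$.

\begin{lemma}\label{shape}
At a general point of each component of $\cW$, the automorphism $\gamma$ is regular on $C\setminus x$ and is regular semisimple at the zeros of $\alpha$. Moreover, in suitable trivializations at $x$,
\[
\varphi_1=z^\mu t,\qquad\varphi_2=z^{w_0\mu},\qquad t\in T(O),\quad t(0)\text{ regular}.
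\]
\end{lemma}
\begin{proof}
The fibre of $Z^\circ$ over $(E,E')$ has tangent space $H^0(\fa^\vee)$, which generates $\fa^\vee$. Hence $\varphi\mapsto\varphi(y)$ is a submersion on this fibre for each $y\neq x$. This proves the first assertion, since non-regular elements have codimension three \cite{Ste}.

Let $G_1=\ker(G(O)\to G)$. Generation at $x$ says that the map from the fibre to the homogeneous space $G_1\backslash G(O)z^\mu G(O)/G_1$ of $G\times G$ is a submersion. So we can write $\varphi_2=z^{w_0\mu}$ and $\varphi_1=k'z^\mu k$, where $k,k'\in G(O)$ have general values at $0$. Factor $k'=u^+t'u^-$ in the big cell. We can move $t'u^-$ across $z^\mu$ and, after changing trivializations, $u^+$ across $z^{w_0\mu}$. Thus we may assume $k'=1$ and $\gamma=z^\nu k$, with $k(0)$ general.

Let $L$ be the centralizer of $\nu$, and factor $k$ in the big cell of the parabolic defined by $\nu$. By conjugation, move the two unipotent factors repeatedly around $z^\nu$ in opposite directions. Each passage increases their order of vanishing, so in the limit $\gamma$ is $G(O)$-conjugate to $z^\nu l$, with $l\in L(O)$ and $l(0)$ general. Then $l$ is $L(O)$-conjugate to some $t\in T(O)$ with $t(0)$ regular. Finally $\varphi_2^{-1}E'$ is determined by $E$ and $\gamma E$, since the convolution map is an isomorphism over the open orbit $\Gr^{\mu^*+\mu}$. So $\varphi_2=z^{w_0\mu}$ in a suitable trivialization of $E'$.
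\end{proof}

The fibres of $\fa_1$ and $\fa_2$ now meet in dimension $r$ at every point. Away from $x$ their intersection is the centralizer of $\gamma$, and at $x$ one checks root by root that it is $\ft$. So $\fz=\fa_1\cap\fa_2$ is a subbundle and $\fe/(\fa_1+\fa_2)=\fz^\vee$. The tangent complex $R\Gamma([\fa_1\oplus\fa_2\to\fe])[1]$ of $\cW$ gives an exact sequence
\begin{equation}\label{tangent}
0\to H^1(\fz)\to T\cW\to H^0(\fz^\vee)\to0 .
\end{equation}

The lifts of $\gamma$ to the simply connected cover $\widetilde G$ form a $\pi_1(G)$-torsor on $C\setminus x$, which extends to $C$ since the group is abelian. After passing to a finite cover of a component of $\cW$, we identify it with a fixed torsor $\eta$. Let $\tau_1,\dots,\tau_r$ be the characters of $\widetilde G$ with fundamental highest weights $\omega_i$, and let $\eta_i$ be the flat unitary line bundles associated with $\eta$ and $\omega_i$. Then
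\[
b=\tau(\gamma)\in\mathsf B:=H^0(\cV),\qquad \cV=\bigoplus_i\eta_i(m_ix),\qquad m_i=\langle\omega_i,\nu\rangle\geq N .
\]
The differential $d\tau$ identifies $\fz^\vee$ with $\cV$. Away from $x$ this is Steinberg's criterion for regularity \cite{Ste}. At $x$ it holds because the Jacobian of $\tau$ on the torus is the Weyl denominator $\delta$, and $\delta(z^\nu t)$ has a pole of order exactly $\sum m_i$. The last map in (\ref{tangent}) is then the differential of $b:\cW\to\mathsf B$. So $b$ is a submersion, and the cotangent spaces of its fibres are $\mathsf A:=H^0(\cV\otimes K_C)$.

\begin{lemma}\label{density}
Under (\ref{tangent}), the density on a component of $\cW$ is a constant multiple of the product of fixed Lebesgue measures on $\mathsf A^*$ and $\mathsf B$.
\end{lemma}
\begin{proof}
Serre duality and multiplication by $\alpha$ give an isomorphism
\begin{equation}\label{eps}
\varepsilon(\cF)\cong\bigotimes_{\alpha(y)=0}\det(\cF\otimes K_C)_y^{-1},
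\end{equation}
which is multiplicative in short exact sequences. Fix bases of the lines $(K_C)_y$. Under (\ref{eps}), the tautological trivialization of $\varepsilon(\cF)\otimes\varepsilon(\cF^\vee)$ is a constant multiple of the one given by the duality of the fibres. Since $\det\fa_y=\det(\ad E)_y$ is trivial, (\ref{eps}) trivializes $\varepsilon(\fa)$. This differs from the trivialization used in (\ref{hecke}) by a unit on $Z_\mu$. Such a unit is locally constant, because the fibres of $p$ are affine bundles over a flag variety and regular functions on $\Bun$ are locally constant.

Put $\cF=\fa_1/\fz$, so that $\fa_2/\fz=\cF^\vee$ and $\fz^\perp/\fz=\cF\oplus\cF^\vee$. The filtration $\fz\subset\fz^\perp\subset\fe$ shows that the square of the isomorphism $K_\cW=\varepsilon(\fz)$ given by (\ref{tangent}) is, up to sign,
\[
\varepsilon(\fa_1)\otimes\varepsilon(\fa_2)=\varepsilon(\fz)^2\otimes\varepsilon(\cF)\otimes\varepsilon(\cF^\vee)=\varepsilon(\fz)^2 .
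\]
It remains to compare volumes at a zero $y$ of $\alpha$, which we measure by the Killing form. The basis $d\tau_i$ of $\fz_y$ has volume $|\delta|$ up to a constant, so the induced generators of $\det(\fa_j/\fz)_y$ have volume $|\delta|^{-1}$. The pairing between $(\fa_1/\fz)_y$ and $(\fa_2/\fz)_y$ is given by $1-\Ad_\gamma$ on $\mathfrak g/\fz_y$, whose determinant has modulus $|\delta|^2$. These factors cancel. So the density corresponds to a fixed generator of $\varepsilon(\cV^\vee)$, as claimed.
\end{proof}

Let $\widetilde T\subset\widetilde G$ be the preimage of $T$. If $y\neq x$ and $b(y)=\tau(t)$ with $t\in\widetilde T$ regular, then $d\tau$ identifies $\cV_y$ with $\ft$. We define three Hermitian forms on it, where $\beta$ runs over the roots and $M_i=\max_{w\in W}|e^{w\omega_i}(t)|$:
\[
P(\xi)=\sum_\beta|\beta(\xi)|^2,\qquad P^0(\xi)=\sum_i\frac{|d\tau_i(\xi)|^2}{M_i^2},\qquad P^1(\xi)=\sum_\beta\Big(1+\frac1{|1-e^\beta(t)|}\Big)|\beta(\xi)|^2 .
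\]
Note that $M_i\geq1$ and $|b_i(y)|\lesssim M_i$. Let $J(b)$ be the determinant, in a fixed basis, of the form $a\mapsto\int_CP(a)$ on $\mathsf A$.

\begin{lemma}\label{prym}
For general $b$, the volume of the fibre $\cW_b$ is at most a fixed constant times $J(b)$.
\end{lemma}
\begin{proof}
Let $\pi:\widetilde C\to C$ be the cameral cover, given over $C\setminus x$ by $\tau(t)=b(y)$. It is smooth for general $b$, and it is split at $x$ by Lemma \ref{shape}. The $W$-invariant $1$-forms on $\widetilde T$ are freely generated by the $d\tau_i$, so $\fz=\pi_*(\ft\otimes\mathcal O)^W$. Dually $\mathsf A=H^0(\widetilde C,\ft\otimes K_{\widetilde C})^W$, and $\int_CP$ is a multiple of the Hodge norm.

Since $\gamma$ is regular, $\pi^*E$ has a tautological $\gamma$-invariant Borel reduction. Its associated $T$-bundle defines a map $\cW_b\to\operatorname{Pic}(\widetilde C)\otimes X_*(T)$. A tangent vector to $\cW_b$ reglues $E$ by a cocycle in $\fz$, so the differential of this map is the isomorphism $H^1(\fz)\cong H^1(\widetilde C,\ft\otimes\mathcal O)^W$. Hence each component of $\cW_b$ is \'etale over a translate of the abelian subvariety with this Lie algebra. By Lemma \ref{density}, the density is pulled back from an invariant one, whose total mass is a constant times $J(b)$ times the volume of this subvariety in the Hodge metric. The latter volume is topological, hence locally constant in $b$. By constructibility, the number of components and their degrees are bounded on a dense open subset of $\mathsf B$.
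\end{proof}

\subsection{Finiteness of the volume}\label{S23}
It remains to show that $\int_{\mathsf B}J(b)\,db<\infty$.

\begin{lemma}\label{loj}
There is an integer $m\geq1$, depending only on $G$, such that $P^0\lesssim P$ and $P(\xi)^{m+1}\lesssim P^0(\xi)P^1(\xi)^m$, uniformly in regular $t$ and in $\xi$.
\end{lemma}
\begin{proof}
Using $W$, assume that $u_j=e^{-\beta_j}(t)$ has modulus at most $1$ for each simple root $\beta_j$. Then $P^0(\xi)=|A(u)\xi|^2$, where the rows $e^{-\omega_i}d\tau_i$ of $A(u)$ are polynomial in $u$. This gives $P^0\lesssim P$. For $\beta>0$, write $u^\beta$ for the monomial equal to $e^{-\beta}$, and consider the compact semialgebraic set
\[
\{(u,\xi,s):\ |u_j|\leq1,\ P(\xi)=1,\ 0\leq s\leq1,\ s|\beta(\xi)|^2\leq|1-u^\beta|\text{ for all }\beta>0\}.
\]
We claim that $A(u)\xi\neq0$ on this set if $s>0$. In that case $\beta(\xi)=0$ whenever $u^\beta=1$. If all $u_j\neq0$, then $\xi$ is fixed by the stabilizer of $t$ in $W$, because for $\widetilde G$ this stabilizer is generated by the reflections in those roots. The differential of $\widetilde T\to\widetilde T/W$ is injective on such vectors. In general, the $i$-th row is $\omega_i$ when $u_i=0$. So $A(u)\xi=0$ puts $\xi$ in the Cartan subalgebra of the simply connected subgroup with simple roots $\{\beta_j:u_j\neq0\}$. There the other rows form the matrix $A$ of that subgroup, and the first case applies.

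The \L ojasiewicz inequality now gives $s^m\lesssim|A(u)\xi|^2$ for some $m$. Take $s=1/P^1(\xi)$.
\end{proof}

Choose $\alpha_1,\alpha_2\in H^0(K_C)$ without common zeros, and give $C$ the metric for which $|\alpha_1|^2+|\alpha_2|^2=1$. Write $|y|=\operatorname{dist}(y,x)$. Put $n=\dim\mathsf A$, and let $y_1,\dots,y_n\neq x$ be distinct points at which $b$ is regular. Summing $P$, $P^0$ or $P^1$ over these points gives forms on $H^0(\cV\otimes K_C^j)$. Denote their determinants in fixed bases by $D_j$, $D_j^0$ and $D_j^1$. They are positive for $j\leq0$, since $n>m_i$. Constants below may depend on $N$, but not on $b$ or the points.

\begin{lemma}\label{pointwise}
For $N\gg0$, we have $D_1\lesssim(1+\|b\|)^{-2/m}\,D_0^1\,\prod_a|y_a|^{-1}$.
\end{lemma}
\begin{proof}
For $-m<j\leq0$, the Koszul sequence of $(\alpha_1,\alpha_2)$,
\[
0\to H^0(\cV\otimes K_C^{j-1})\to H^0(\cV\otimes K_C^j)^{\oplus2}\to H^0(\cV\otimes K_C^{j+1})\to0,
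\]
is exact. Its first map is isometric and its second does not increase norms. So $D_{j+1}D_{j-1}\lesssim D_j^2$, whence $(D_1/D_0)^m\lesssim D_0/D_{-m}$. By H\"older's inequality, Lemma \ref{loj} holds for the summed forms. Hadamard's inequality, in a basis orthogonal for both the sums of $P^0$ and of $P^1$, gives $D_0^{m+1}\lesssim D_0^0(D_0^1)^m$. Also $D_{-m}\gtrsim D^0_{-m}$. Therefore
\begin{equation}\label{ratio}
D_1\lesssim D_0^1\,(D_0^0/D_{-m}^0)^{1/m}.
\end{equation}

The form $P^0$ is diagonal, so the last ratio is a product over $i$. Fix $i$, and put $\mathcal L=\eta_i(m_ix)$ and $Q(f)=\sum_a|f(y_a)|^2/M_i(y_a)^2$. Set $\ell=m(2g-2)$, $\ell'=\ell+2g-1$ and $k=m_i-\ell'$. From a sufficiently long fixed list of sections of $K_C^m$ with disjoint reduced divisors, choose one whose divisor $\Sigma$ is at distance $\gtrsim1$ from $x$, from all $y_a$, and from the zeros of $b_i$ if $b_i\neq0$. Multiplication by this section identifies $H^0(\mathcal L\otimes K_C^{-m})$ with the kernel of restriction to $\Sigma$. By Fischer's inequality, the $i$-th factor of the ratio is $\lesssim\prod_{j=1}^\ell Q(f_j)$ for any $f_j\in H^0(\mathcal L)$ whose matrix of values on $\Sigma$ has determinant of modulus $\gtrsim1$.

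Order the points so that $|y_1|\leq\dots\leq|y_n|$. The bundle $\mathcal L(-y_1-\dots-y_k-\Sigma)$ has degree $2g-1$, hence no $H^1$. So we can take $f_j$ vanishing at $y_1,\dots,y_k$ with the identity matrix of values on $\Sigma$. By compactness of the set of such divisors, we can arrange
\[
|f_j(y)|\lesssim|y|^{-m_i}\prod_{a\leq k}\operatorname{dist}(y,y_a).
\]
For $a>k$ this gives $|f_j(y_a)|\lesssim|y_a|^{-\ell'}$, so $Q(f_j)\lesssim\prod_{a\leq k}|y_a|^{-2\ell'/k}$. If $\|b_i\|\geq1$, replace $f_1$ by $b_i/\|b_i\|$. Its values on $\Sigma$ have modulus $\gtrsim1$, and $Q(f_1)\lesssim\|b_i\|^{-2}$. Thus the $i$-th factor is $\lesssim(1+\|b_i\|)^{-2}\prod_a|y_a|^{-2\ell\ell'/k}$. Since $\ell,\ell'$ are independent of $N$ and $k\geq N-\ell'$, the lemma follows from (\ref{ratio}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{HS}]
Fix the points $y_a$, and let $t_a$ be local solutions of $\tau(t_a)=b(y_a)$. By the Cauchy-Binet formula, $D_0^1\,db$ is a finite sum of pull-backs of the measure
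\[
\prod_{l=1}^{\dim\mathsf B}\big(1+|1-u_l|^{-1}\big)\,|du_l/u_l|^2
\]
under multivalued maps whose components $u_l$ have the form $e^\beta(t_a)$. By B\'ezout's theorem, the number of isolated points in their fibres is bounded independently of the $y_a$. On the set $\|b\|\leq2^j$ we have $\big|\log|u_l|\big|\lesssim j+\Lambda$, where $\Lambda=1+\sum_a\big|\log|y_a|\big|$. The change of variables formula gives
\[
\int_{\|b\|\leq2^j}D_0^1\,db\lesssim(j+\Lambda)^{\dim\mathsf B}.
\]
The Cauchy-Binet formula also gives $J(b)\lesssim\int_{C^n}D_1$. By Lemma \ref{pointwise},
\[
\int_{\mathsf B}J(b)\,db\lesssim\int_{C^n}\sum_{j\geq0}2^{-2j/m}(j+\Lambda)^{\dim\mathsf B}\prod_a|y_a|^{-1}<\infty .
\]
Since $\cW$ has finitely many components, Lemmas \ref{density} and \ref{prym} finish the proof.
\end{proof}

\section{A Hidden Action of Functions on the Dual Group}\label{S3}
In this section we place the Hecke operators in a larger commutative algebra, which acts on $\cH^{-\infty}$. We use the sesquilinear pairings of $D$-modules recalled in (A1). Put $\DD=D_{\Bun}\otimes K^{-1/2}$. An element of $\cH^{-\infty}$ is the same as a pairing of $\DD$ with itself, and $\cA$ acts through the endomorphisms $\cD$ of $\DD$.

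\subsection{Convolution of pairings}
Let $\cS_V$ be the $D$-module on $\Gr$ corresponding to a representation $V$ of $\check G$ under the geometric Satake equivalence \cite{MV}. Convolution with $\cS_V$ is a twisted external product followed by a projective direct image. So a pairing $\kappa$ of $\cS_V$ with $\cS_{V'}$ and a pairing $u$ of $M$ with $M'$ give a pairing $\kappa*u$ of $\cS_V*M$ with $\cS_{V'}*M'$. By (A1), this construction is natural and associative.

\begin{lemma}\label{satake}
Pairings of $\cS_V$ with $\cS_{V'}$ can be identified with sesquilinear forms on $V\times V'$ invariant under the compact form of $\check G$, naturally in $V$ and $V'$, so that convolution corresponds to tensor product.
\end{lemma}
\begin{proof}
Pairings are represented by the Hermitian dual $\dagger$, which preserves the Satake category and fixes its simple objects. A convolution of perfect pairings is perfect, so $\dagger$ is monoidal. It is symmetric, because the commutativity constraint and the convolution of pairings are both determined, through fusion, by external products off the diagonal of $C^2$. Invariant forms are represented by a second antilinear contravariant symmetric monoidal equivalence fixing the simple objects. The two differ by a linear symmetric monoidal autoequivalence of $\operatorname{Rep}\check G$ fixing the simple objects. By Tannaka duality, this comes from an inner automorphism, so it is isomorphic to the identity.
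\end{proof}

\subsection{Hecke operators as matrix coefficients}
On a coordinate disc centred at $x$, trivialize the universal oper so that
\[
\nabla=\partial_z+p_{-1}+a(z),\qquad s_\lambda=v_\lambda .
\]
Here $p_{-1}$ is the sum of the negative simple root vectors, and $a(z)\in\check{\mathfrak b}\otimes\cD$. Let $\Psi_\chi(z)\in\check G$ be the solution of $\Psi^{-1}\partial_z\Psi=p_{-1}+a(z)$ at $\chi$ with $\Psi_\chi(0)=1$. Put
\[
R=\C[\Op\times\overline{\Op}\times\check G],\qquad B_\lambda(z,\bar z)=c_\lambda\langle h\Psi_\chi(z)v_\lambda,\Psi_{\chi'}(z)v_\lambda\rangle\in R[[z,\bar z]],
\]
where $(\chi,\chi',h)$ denotes a point of $\operatorname{Spec}R$.

\begin{proposition}\label{action}
For suitable constants $c_\lambda\neq0$, the action of $\cA$ on $\cH^{-\infty}$ extends to an action of $R$ with the following property. For $\psi\in\cH$, the function $z\mapsto H_\lambda(z)\psi\in\cH^{-\infty}$ is smooth, and its Taylor series at $x$ is $B_\lambda\psi$.
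\end{proposition}
\begin{proof}
By (A3), a local section $v$ of the universal oper bundle $V_{\Op}$ gives a morphism $\DD\to\cS_V*\DD$ at each point of the disc. For $u\in\cH^{-\infty}$ define
\[
H_\kappa(v,v')u=(\kappa*u)\circ(v\otimes\overline{v'})\in\cH^{-\infty}.
\]
This depends smoothly on the point. Indeed, in a local product chart of the Hecke stack, the external product of $\kappa$ and $u$ is constant along $C$, and the direct image is taken by a proper map over $C$. Since the isomorphism in (A3) respects the connections along $C$,
\begin{equation}\label{flat}
\partial_zH_\kappa(v,v')=H_\kappa(\nabla v,v'),\qquad\partial_{\bar z}H_\kappa(v,v')=H_\kappa(v,\nabla v').
\end{equation}
Since it is linear over both $\cD$ and $D_{\Bun}$, we have $H_\kappa(v,v')T=H_\kappa(Tv,v')=TH_\kappa(v,v')$ for $T\in\cD$, and likewise for $\overline T$ and $v'$. Its compatibility with tensor products gives
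\[
H_{\kappa_1}(v_1,v_1')H_{\kappa_2}(v_2,v_2')=H_{\kappa_1\otimes\kappa_2}(v_1\otimes v_2,v_1'\otimes v_2').
\]
The construction is natural in $V$ and $V'$, and gives the identity for the trivial representation. By Lemma \ref{satake} and the Peter-Weyl theorem, sending the matrix coefficient $h\mapsto\kappa(hv,v')$ to the value of $H_\kappa(v,v')$ at $x$ is therefore an action of $\C[\check G]$ commuting with $\cA$.

Let $\kappa$ be the canonical pairing on $\cS_{V_\lambda}$, which is a non-zero multiple of $\langle\ ,\ \rangle$. By (A3), $s_\lambda$ is induced by the twisted top form $\sigma_\lambda$ on $\Gr^\lambda$, and by (A1), $\kappa(\sigma_\lambda,\sigma_\lambda)$ is the measure $|\sigma_\lambda|^2$. So on locally integrable half-densities, $H_\kappa(s_\lambda,s_\lambda)$ is the integral operator (\ref{hecke}) up to a non-zero constant. The formula for the Taylor series follows from (\ref{flat}) and $\Psi\circ\nabla=\partial_z\circ\Psi$.
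\end{proof}

\section{The Spectrum of the Quantum Hitchin System}\label{S4}
In Subsection \ref{S41} we attach a point of $\cZ$ to each Hecke eigenvector. In Subsection \ref{S42} we show that no oper is missed, and in Subsection \ref{S43} we conclude.

\subsection{From eigenvectors to real opers}\label{S41}

\begin{lemma}\label{kernel}
If $\psi\in\cH$ and $H_\lambda(y)\psi=0$ for all $y$ near $x$, then $\psi=0$.
\end{lemma}
\begin{proof}
We claim that $B_\lambda(z,0)$ is a non-zero series at every point of $\operatorname{Spec}R$. For general $z$, the curve $h\Psi_\chi(z)\check B$ in the flag variety stays in one orbit $\check N^-w\check B$. Its tangent vector has a non-zero component in every negative simple root space, and it is tangent to the orbit. So $w$ sends all negative simple roots to negative roots, and $w=1$. Thus $h\Psi_\chi(z)$ lies in the big cell for general $z$, which proves the claim. By the Nullstellensatz, the coefficients of $B_\lambda$ generate the unit ideal of $R$. They annihilate $\psi$ by Proposition \ref{action}.
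\end{proof}

Together with Corollary \ref{compact}, this shows that $\cH$ is the orthogonal sum of finite dimensional joint eigenspaces of the Hecke operators.

\begin{proposition}\label{eigen}
Each joint eigenspace determines a point $(\chi,\chi^*,h)\in\cZ$ such that its vectors satisfy the equations of Theorem \ref{main}(2) in $\cH^{-\infty}$. The opers $\chi$ obtained in this way form a closed discrete subset $\Op_{\cH}\subset\Op$.
\end{proposition}
\begin{proof}
Let $\psi\neq0$ have eigenvalues $\Phi_\lambda(y)$. They are smooth and multiplicative in $\lambda$. By Lemma \ref{kernel}, applied to a regular $\lambda$, they are all non-zero on a dense open subset of $C$. Take $x$ in this subset, and put $R'=R/\operatorname{Ann}(\psi)$. Over $R'$, each $B_\lambda$ equals the Taylor series of $\Phi_\lambda$, which is invertible and has scalar coefficients. Hence
\[
h\Psi(z)=n^-(z)\,t(z)\,n^+(z)\in(\check N^-\check T\check N)(R'[[z]]),\qquad t(z)\in\check T(\C[[z]]).
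\]
The gauge transformation $n^+$ takes $\nabla$ to $\partial_z+(n^-t)^{-1}\partial_z(n^-t)$. This connection form lies both in $\check{\mathfrak b}^-$ and in $p_{-1}+\check{\mathfrak b}$, so the connection is the Miura oper
\begin{equation}\label{miura}
\partial_z+p_{-1}+t^{-1}\partial_zt .
\end{equation}
It has scalar coefficients. Restriction of opers to the formal disc is a closed embedding, so $\cD\to R'$ factors through a character $\chi$. The gauge action of $\check N$ on oper connections is free, so $n^+$ has scalar coefficients too. The same argument in $\bar z$ shows that $\overline{\cD}$ acts by a character, given by some $\chi'$, and that $n^-(0)$ is scalar. Thus $R'=\C$, and the resulting point of $\operatorname{Spec}R$ depends only on the $\Phi_\lambda$. Since $\overline{\Phi_\lambda}=\Phi_{\lambda^*}$, the Miura oper of $\chi'$ is obtained from (\ref{miura}) by applying $*$. So $\chi'=\chi^*$.

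We have shown that $\psi$ is an eigenvector of all $H_\kappa(v,v')$ on a dense subset of $C$, hence everywhere by continuity. At each point the eigenvalues are the matrix coefficients of an element of $\check G$, and they are flat by (\ref{flat}). So they define an isomorphism $h:\rho_\chi\to\vartheta\rho_{\chi^*}$, and $\Phi_\lambda=c_\lambda h_\lambda(s_\lambda,s_\lambda)$.

Suppose that distinct $\chi_j\in\Op_\cH$ converge in $\Op$, and let $h_j\in\check G$ be the values at a fixed point $x$ of corresponding isomorphisms. Opers are irreducible, and $\check G$ acts properly on irreducible representations of $\pi_1(C)$. So the $h_j$ converge along a subsequence. For $\lambda\neq0$, the eigenvalues of $H_\lambda$ then converge near $x$ to a function $B_\lambda$, which is not identically zero by the proof of Lemma \ref{kernel}. But the eigenvalues of a compact operator along an orthonormal sequence tend to zero. This contradiction proves the last assertion.
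\end{proof}

\subsection{From opers to eigenvectors}\label{S42}
Let $U\subset\Bun^\circ$ be the very stable locus, $E\in U$ a very general point and $i$ its inclusion into $\Bun$. The map $i$ is affine and locally closed. It is not closed, since $E$ specializes to unstable bundles. So we have three regular holonomic $D$-modules
\[
M=i_!\C\twoheadrightarrow\IC(E)\hookrightarrow i_*\C=M^\dagger .
\]
Let $k$ be the tautological pairing of $M$ with $M^\dagger$.

\begin{lemma}\label{clean}
The map $\RHom(\DD,M)\to\RHom(\DD,M^\dagger)$ is an isomorphism. Both sides are concentrated in degree $0$, where they are the space of holomorphic derivatives of the delta function at $E$.
\end{lemma}
\begin{proof}
For $M^\dagger$, the description follows by restricting to $\Bun^\circ$. The stack $\Bun$ has a countable atlas of finite type charts and $E$ is very general. So the slice $\{E\}\times\Bun$ is non-characteristic for the direct images of $\mathcal O$ under the diagonal, and $M\to M^\dagger$ is, up to a shift, the restriction of the map in (A6). Its cone is therefore filtered by Eisenstein series. By (A6) again, $\RHom(\DD,-)$ kills these and depends only on a quasi-compact open substack, where the filtration is finite.
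\end{proof}

\begin{lemma}\label{tempered}
For all $\sigma:\DD\to M$ and $\sigma':\DD\to M^\dagger$, the element $k(\sigma,\sigma')\in\cH^{-\infty}$ lies in $\cA\cdot\cH$.
\end{lemma}
\begin{proof}
Let $\Gamma\subset U\times\Bun$ be the image of the diagonal of $U$, and let $\sigma_\Gamma$ be its canonical delta section, with values in $K^{1/2}\boxtimes K^{1/2}$. The measure $\mathbf k=|\sigma_\Gamma|^2$ is the kernel of the inclusion of compactly supported continuous half-densities on $U$ into $\cH^{-\infty}$. It is locally finite on $U\times\Bun$ by Corollary \ref{compact}. By (A1), $\sigma_\Gamma$ is a section of $\IC(\Gamma)$, and $\mathbf k$ is its pairing with itself.

For $T\in\cD$, the action of $T$ on $\sigma_\Gamma$ in the second variable agrees over $U\times U$ with that of its transpose in the first. Since $\IC(\Gamma)$ has no sections supported on the boundary of $\Gamma$, they agree everywhere. So the same holds for the action of $\cA$ on $\mathbf k$. By (A2), some $A=\sum_j(T_j\overline T_j)^{n_j}\in\cA$ is elliptic on $U$. Pairing $\mathbf k$ with a test function in the second variable gives a measure on $U$ whose images under all powers of $A^t$ are measures. Hence $\mathbf k$ is smooth in the first variable. It therefore defines an $\cA$-linear map $\iota$ from compactly supported distributions on $U$ to $\cH^{-\infty}$, extending the inclusion above. A parametrix writes any such distribution as $A^jf+f'$, with $f,f'$ continuous and compactly supported in $U$. So the image of $\iota$ lies in $\cA\cdot\cH$.

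The slice $\{E\}\times\Bun$ is non-characteristic for $\IC(\Gamma)$. So $\IC(\Gamma)$ restricts to $\IC(E)$, and its pairing restricts to the canonical one. The holomorphic derivatives of $\sigma_\Gamma$ in the first variable restrict to global sections of $\IC(E)$. By Lemma \ref{clean}, these span $\Hom(\DD,M^\dagger)$. Thus $\sigma'$ and the image of $\sigma$ are such sections, and $k(\sigma,\sigma')$ is their pairing in $\IC(E)$. This pairing is a derivative of $\mathbf k$ in the first variable evaluated at $E$, which lies in the image of $\iota$.
\end{proof}

For $\chi\in\Op$, let $\mathfrak m_\chi\subset\cD$ be its maximal ideal and put $\Delta_\chi=\DD/\mathfrak m_\chi\DD$.

\begin{lemma}\label{obstruction}
If $(\chi,\chi',h)\in\cZ$, then $k(\sigma,\sigma')\notin\mathfrak m_\chi\cH^{-\infty}$ for some $\sigma,\sigma'$.
\end{lemma}
\begin{proof}
The functor $\dagger$ commutes with convolution. So by Lemma \ref{satake}, $\Delta_\chi^\dagger$ is a Hecke eigensheaf with eigenvalue $\vartheta\rho_\chi\cong\rho_{\chi'}$. Both it and $\Delta_{\chi'}$ are irreducible on each component by (A4). Hence $\Delta_\chi^\dagger\cong\Delta_{\chi'}$ by (A5).

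Since $\DD$ is flat over $\cD$, the Koszul complex of $d$ coordinates generating $\mathfrak m_\chi$ resolves $\Delta_\chi$. Projection to its leftmost term is a morphism $e:\Delta_\chi\to\DD[d]$ with $T\circ e=0$ for all $T\in\mathfrak m_\chi$. Define $e':\Delta_{\chi'}\to\DD[d]$ in the same way. Composing $u\in\cH^{-\infty}$ with $e\otimes\overline{e'}$ gives a morphism $\Delta_\chi\otimes\overline{\Delta_{\chi'}}\to\Db[2d]$. By (A1), this is a class
\[
\operatorname{ob}(u)\in\Hom(\Delta_{\chi'},\Delta_\chi^\dagger[2d]).
\]
The map $\operatorname{ob}$ is additive and vanishes on $\mathfrak m_\chi\cH^{-\infty}$. By naturality, $\operatorname{ob}(k(\sigma,\sigma'))$ is, up to sign, the composition
\begin{equation}\label{composition}
\Delta_{\chi'}\xrightarrow{\ \sigma'e'\ }M^\dagger[d]\xrightarrow{\ (\sigma e)^\dagger\ }\Delta_\chi^\dagger[2d]\cong\Delta_{\chi'}[2d].
\end{equation}

The complex $\RHom(\Delta_\chi,M)$ is the Koszul complex of $\RHom(\DD,M)$, and the latter is concentrated in degree $0$ by Lemma \ref{clean}. So every morphism $\Delta_\chi\to M[d]$ has the form $\sigma e$. Likewise every morphism $\Delta_{\chi'}\to M^\dagger[d]$ has the form $\sigma'e'$. Hence both arrows in (\ref{composition}) can be chosen arbitrarily. The first can be non-zero, because $\Hom(\Delta_{\chi'},M^\dagger[d])$ is dual to the fibre of $\Delta_{\chi'}$ at $E$, which is non-zero by (A2).

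By (A5), $\Delta_{\chi'}$ corresponds to a shifted skyscraper sheaf $\mathcal P$ at a closed smooth point of a stack of dimension $2d$, whose finite stabilizer acts trivially on the tangent space. Serre duality identifies $\Hom(\mathcal Q,\mathcal P[2d])$ with $\Hom(\mathcal P,\mathcal Q)^*$ for every object $\mathcal Q$, through composition followed by a trace. So the second arrow can be chosen to make (\ref{composition}) non-zero.
\end{proof}

\begin{proposition}\label{onto}
If $(\chi,\chi',h)\in\cZ$, then $\chi\in\Op_\cH$.
\end{proposition}
\begin{proof}
Suppose not, and let $T_1,\dots,T_d$ be coordinates on $\Op$ centred at $\chi$. Since $\Op_\cH$ is closed, $\sum_l|T_l|^2$ has a positive lower bound on it. Decompose $\psi\in\cH$ as an orthogonal sum $\sum_j\psi_j$ of Hecke eigenvectors, with opers $\chi_j$, and put
\[
u_l=\sum_j\frac{\overline{\chi_j(T_l)}}{\sum_{l'}|\chi_j(T_{l'})|^2}\,\psi_j\in\cH .
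\]
By Proposition \ref{eigen} and the continuity of $\cH\subset\cH^{-\infty}$, we have $\psi=\sum_lT_lu_l$ in $\cH^{-\infty}$. As $\cA$ is commutative, it follows that $\cA\cdot\cH\subset\mathfrak m_\chi\cH^{-\infty}$. This contradicts Lemmas \ref{tempered} and \ref{obstruction}.
\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{S43}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Part (1) is Corollary \ref{compact} together with Lemma \ref{kernel}. By Propositions \ref{eigen} and \ref{onto}, $\Op_\cH$ is the set of all real opers, and it is closed and discrete. If $(\chi,\chi',h)\in\cZ$, then $\chi$ is real, so $\rho_{\chi'}\cong\rho_{\chi^*}$. Hence $\chi'=\chi^*$ by (A2), which proves (3).

Fix a real oper $\chi$. On a component of $\Bun$, an eigendistribution of $\cA$ with eigenvalue $(\chi,\chi^*)$ is a morphism $\Delta_{\chi^*}\to\Delta_\chi^\dagger$. By (A4) these form a space of dimension at most one. On the other hand, there is a Hecke eigenvector $\psi\in\cH$ with this eigenvalue. The operator $H_\lambda$ translates $\pi_0(\Bun)=\pi_1(G)$ by the class of $\lambda$, up to a sign convention. So multiplying $\psi$ by the characters of $\pi_1(G)$ gives $|\pi_1(G)|$ Hecke eigenvectors with distinct eigenvalues and the same oper. They must span the space of eigendistributions, which is therefore one dimensional on each component and contained in $\cH$. Their isomorphisms $h$ are distinct. The possible $h$ form a torsor under the centre of $\check G$, which has order $|\pi_1(G)|$, so each occurs exactly once. This proves (2) and Corollary \ref{cor}.
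\end{proof}

\section{Morphism Spaces between Coisotropic A-branes and Their Duals}\label{S5}
We close with the physical reading of Theorem \ref{main}. S-duality sends $\Bcc$ and $\oBcc$ to B-branes supported on the holomorphic and the antiholomorphic opers, which are two complex Lagrangians in the moduli space of $\check G$-local systems \cite{GaiWit}. Their intersection, with the central automorphisms retained, is $\cZ$. Theorem \ref{main}(2) gives
\[
\Hom(\oBcc,\Bcc)\cong\ell^2(\cZ),
\]
with the 't Hooft operators $H_\lambda(x)$ acting as the Wilson operators $c_\lambda h_\lambda(s_\lambda,s_\lambda)$. Theorem \ref{main}(3) shows that all intersection points are isolated and are fixed by complex conjugation, as one expects from the positivity of the Hermitian product on the A-model side.

Two questions are not addressed here. One is the formula of \cite[Appendix B]{GaiWit} for the norms of the eigenvectors. The other is the comparison of $\cH$ with the kernel of the Dirac operator of \cite{LY} on the non-compact Hitchin moduli space.

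\appendix
\section{Recollections on $D$-modules and Geometric Langlands}\label{App}
We state here the results quoted in Sections \ref{S3} and \ref{S4}.

\subsection*{(A1) Pairings}
Let $\Db$ be the sheaf of distributions. A \emph{pairing} of $D$-modules $M$ and $M'$ is a $D\otimes\overline D$-linear map $M\otimes\overline{M'}\to\Db$ in the analytic topology. Pairings admit smooth inverse images, external products and projective direct images, compatibly with composition and smooth base change, and they satisfy Kashiwara's equivalence for closed embeddings \cite[Chapter 12]{SS}. So they are defined on stacks by charts and on singular varieties by embeddings.

For regular holonomic $M$, Kashiwara \cite{Kas} shows that $R\mathcal{H}om_D(M,\Db)$ is concentrated in degree $0$ and is the conjugate of a regular holonomic module $M^\dagger$. Under the Riemann-Hilbert correspondence, $\dagger$ is Verdier duality followed by complex conjugation. It commutes with the three operations above. For regular holonomic $M'$, morphisms $M\otimes\overline{M'}\to\Db[j]$ correspond to morphisms $M'\to M^\dagger[j]$.

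The intermediate extension $\IC(Y)$ of a smooth locally closed subvariety $Y$ has a canonical perfect pairing. If $\sigma$ is an algebraic top form on $Y$, possibly twisted by a line bundle on the ambient space, and $|\sigma|^2$ is locally finite on the ambient space, then $\sigma$ is a section of $\IC(Y)$ and its pairing with itself is $|\sigma|^2$. Indeed, $\sigma$ extends holomorphically to a resolution of $\overline Y$, and the direct image of the canonical sheaf lies in the summand $\IC(Y)$ of the direct image $D$-module \cite{Sai}.

\subsection*{(A2) The quantum Hitchin system \cite{BD}}
The module $\DD$ is flat over $\cD$ and represents the functor $R\Gamma(\Bun,-\otimes K^{1/2})$. The symbols of suitable generators of $\cD$ are the Hitchin Hamiltonians. Over the very stable locus, which is open and dense, they vanish simultaneously only on the zero section, and $\Delta_\chi$ is a vector bundle of positive rank. Each $\rho_\chi$ is irreducible, has only central automorphisms, and determines $\chi$.

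\subsection*{(A3) The Hecke property \cite{BD}}
There are isomorphisms $\cS_V*\DD\cong\DD\otimes_\cD V_{\Op}$ of $D$-modules on $\Bun\times C$, which are $\cD$-linear, natural in $V$ and compatible with tensor products. The square root of the trivialization used in (\ref{hecke}) is a twisted top form $\sigma_\lambda$ on $\Gr^\lambda$. It is square integrable, since Schubert varieties have rational singularities \cite{BK}. The section of $\cS_{V_\lambda}*\DD$ that it induces is $1\otimes s_\lambda$, up to a non-zero constant. See Sections 5.4, 5.5 and 8.1 of \cite{BD}, and the account in \cite{EFK2}.

\subsection*{(A4) Regularity and irreducibility}
The module $\Delta_\chi$ is regular holonomic \cite{AGKRRV} and is irreducible on each component of $\Bun$ \cite[Theorem 11.2.1.2]{FR}.

\subsection*{(A5) The geometric Langlands equivalence \cite{GLC}}
The derived category of $D$-modules on $\Bun$ is equivalent, compatibly with Hecke functors, to the category of ind-coherent sheaves with nilpotent singular support on the stack of de Rham $\check G$-local systems. The Hecke eigensheaves with a given irreducible eigenvalue correspond to the sums of shifts of the skyscraper sheaf at that point. Irreducible local systems are closed smooth points, at which the stack has dimension $2d$.

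\subsection*{(A6) Cuspidality and the diagonal}
Consider the natural map $\operatorname{diag}_!\mathcal O\to\operatorname{diag}_*\mathcal O$ on $\Bun\times\Bun$. By Gaitsgory \cite[Section 3]{Gai}, using work of Schieder, the $!$-restriction of its cone to $\{E\}\times\Bun$ has a filtration whose subquotients are Eisenstein series $\operatorname{Eis}_*$ from proper parabolic subgroups. The filtration is finite on each quasi-compact open substack. By Drinfeld-Gaitsgory \cite{DG}, a cuspidal $D$-module has no non-zero derived morphisms to such Eisenstein series and is the $!$-extension of its restriction to a quasi-compact open substack. The module $\DD$ is cuspidal. This follows from (A3) and the irreducibility of opers, by \cite{GLC}; see also \cite[Lemma 4.5]{CW}.

\end{document}
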